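\documentclass[reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pres}{\mathsf{P}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Ballistic transport in periodic hyperbolic media}
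\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 81Q10; Secondary: 20F67, 47A10}
\keywords{Ballistic transport, absolutely continuous spectrum, periodic graphs, hyperbolic groups}

\begin{abstract}
Every periodic Schr\"odinger operator on a periodic Gromov hyperbolic graph is shown to have a band of purely absolutely continuous spectrum at the top of its spectrum. Localized states with a component in this band, in particular point masses, satisfy $\norm{|x|^m\e^{-\ii tH}\psi}\asymp t^m$ for all $m>0$, with no time average. For states in the band we compute the exact limit. This covers the regular tilings of the hyperbolic plane and the Cayley graphs of all non-elementary hyperbolic groups. Boutet de Monvel and Sabri had obtained a time-averaged lower bound in the case of trees. The main step is to continue the Green function analytically through the spectral edge, with bounds that are uniform in space.
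\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
A wave packet is ballistic when its distance to the origin grows linearly in time. Let $H$ be a Schr\"odinger operator on a graph of bounded degree with origin $o$, and let $X$ be multiplication by $|x|=d(x,o)$. The bound $\norm{X^m\e^{-\ii tH}\psi}\lesssim t^m$ holds for all localized $\psi$, and the problem is to match it from below. The survey \cite{DMY} compares several versions of this property.

Two mechanisms are known to produce it in periodic media. For the period group $\mathbb Z^d$ there is Floquet theory. It gives the limit of the normalized moments, by Asch and Knauf \cite{AK} for $m=1$ and by Boutet de Monvel and Sabri \cite{BS} for all orders. On trees the Green function factorizes exactly along paths. Building on work on the Anderson model \cite{Kl,AW}, Theorem~4.1 of \cite{BS} uses this to show that periodic operators on universal covers of finite graphs satisfy
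\begin{equation}\label{eq:BS}
\liminf_{\eta\downarrow0}\ \eta^{2m+1}\int_0^\infty\e^{-2\eta t}\norm{X^m\e^{-\ii tH}\delta_o}^2\dd t>0 .
\end{equation}
Remark~4.2 of \cite{BS} asks for general initial states, for the removal of the average, and for the exact limit.

Trees are the simplest hyperbolic graphs. On the next simplest, the tilings of the hyperbolic plane, neither mechanism is available. Nor do periodicity and non-amenability suffice: some Cayley graphs of lamplighter groups over free groups have a basis of finitely supported eigenvectors \cite{LNW}.

For general hyperbolic groups the closest results concern random walks. Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{Go} proved that Ancona's approximate factorization of the Green function \cite{An} persists up to the spectral edge. They deduced a square root singularity when the edge is approached from outside the spectrum, as Lalley \cite{La} had found for free groups. Such asymptotics do not determine the spectral type. To our knowledge, even the existence of absolutely continuous (AC) spectrum was not known in this generality.

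\subsection{Contents}
Section~\ref{sec:model} states the main result, Theorem~\ref{thm:main}. It extends \eqref{eq:BS} from trees to all periodic hyperbolic graphs, removes the time average, and gives the exact limit in a band of energies. There is no spectral hypothesis and no smallness condition.

Section~\ref{sec:green} is the core of the paper. We write the Green function as its value at the edge times an exponential, and solve for the exponent by a bifurcation argument in a Banach space. Section~\ref{sec:dyn} derives the limiting distribution and the moments. In Section~\ref{sec:trees} we return to trees, where the whole spectrum can be treated, and answer the question of \cite{BS}. On other hyperbolic graphs we do not determine the spectral type or the speed below the top band, and we do not consider random potentials.

Appendix~\ref{sec:app} proves the upper bound and the estimates at the edge. The latter are due to \cite{GL,Go} for Cayley graphs. We adapt their proofs because we need several orbits of vertices and a potential.

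\section{Periodic hyperbolic graphs}\label{sec:model}

\subsection{Preliminaries}
Consider a connected locally finite graph with vertex set $V$, and put $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$. We call it a \emph{periodic hyperbolic graph} if the following two conditions hold.
\begin{itemize}
\item A group $\Gamma$ of automorphisms, not virtually cyclic, acts freely on $V$ with finitely many orbits.
\item For some $\delta\ge0$ and all vertices,
\begin{equation}\label{eq:hyp}
(x|y)_w\ge\min\{(x|z)_w,(y|z)_w\}-\delta .
\end{equation}
\end{itemize}
Infinite virtually cyclic groups give $\mathbb Z$-periodic graphs, which fall under Floquet theory.

We freely use basic hyperbolic geometry \cite{GH}. Geodesic triangles and quadrilaterals are uniformly thin. If $\sigma_0=x,\dots,\sigma_n=y$ is a geodesic, denoted $[x,y]$, then
\begin{equation}\label{eq:jh}
d(z,\sigma_i)=h+|i-j|+O(1),\qquad\text{where } j=(y|z)_x,\quad h=(x|y)_z .
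\end{equation}
The group $\Gamma$ has exponential growth, and it contains elements $g_1,g_2,g_3$ of infinite order with six distinct fixed points at infinity.

Constants $c,C>0$ may change from line to line. We fix a set $V_f$ of representatives of $V/\Gamma$, and write $\cP_n$ for the set of $\Gamma$-orbits of ordered pairs at distance $n$.

\begin{lemma}\label{lem:glue}
There is $K$ such that for all $a,b,x,y\in V$, some $\gamma\in\Gamma$ satisfies $d(\gamma b,x)\le K$ and $d(\gamma a,y)\ge d(a,b)+d(x,y)$.
\end{lemma}

\begin{proof}
We may assume $b,x\in V_f$. Put $\gamma_i=g_i^N$. For $i\ne k$, the products $(\gamma_io|\gamma_ko)_o$ and $(\gamma_i^{-1}o|\gamma_k^{-1}o)_o$ are bounded by a constant $K_0$ independent of $N$. By \eqref{eq:hyp}, each of $(y|\gamma_io)_o$ and $(a|\gamma_i^{-1}o)_o$ exceeds $K_0+\delta$ for at most one $i$. For a remaining index and large $N$, \eqref{eq:hyp} gives $(\gamma_ia|y)_o\le K_0+2\delta$. Hence $d(\gamma_ia,y)\ge|a|+|\gamma_io|+|y|-4K_0-6\delta$, and it suffices to fix $N$ large.
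\end{proof}

Shortening $[\gamma a,y]$ by at most $K$ steps defines a \emph{gluing map} $\cP_m\times\cP_n\to\cP_{m+n}$. The points $\gamma b$ and $x$ lie at bounded distance from the $m$-th vertex of this geodesic, so the fibers of the map have bounded size. Conversely, cutting geodesics gives an injection $\cP_{m+n}\to\cP_m\times\cP_n$.

\subsection{The Schr\"odinger operator}
Let $H=\mathcal A+Q$ on $\ell^2(V)$, where $Q$ is real and $\Gamma$-invariant, and $\mathcal A$ is the adjacency matrix. We allow positive symmetric $\Gamma$-invariant weights on the edges. Let $E=\max\sigma(H)$, let $\mu_\psi$ be the spectral measure of $\psi$, and set
\[
G_z=(z-H)^{-1},\qquad g_\lambda(x,y)=G_{\lambda+\ii0}(x,y).
\]
The speed at energy $\lambda$ will be
\begin{equation}\label{eq:v}
v(\lambda)=\lim_{n\to\infty}\frac{n\sum_{\cP_n}|g_\lambda|^2}{\sum_{\cP_n}\Im(\overline{g_\lambda}\,\partial_\lambda g_\lambda)} .
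\end{equation}

\begin{theorem}\label{thm:main}
For every such $H$ on a periodic hyperbolic graph, there is a nonempty interval $I=(E_0,E)$ with the following properties.
\begin{enumerate}
\item[(a)] The spectrum is purely AC in $\overline I$. The spectral measure of the pair $\delta_x,\delta_y$ has density $a_{x,y}(\lambda)\sqrt{E-\lambda}$ there, with $a_{x,y}$ analytic on $\overline I$ and $a_{x,x}>0$.
\item[(b)] The limit \eqref{eq:v} exists on $I$, and $v(\lambda)\asymp\sqrt{E-\lambda}$. If $m>0$, $\psi=\one_I(H)\psi$ and $\norm{X^m\psi}<\infty$, then
\begin{equation}\label{eq:limit}
\lim_{t\to+\infty}\frac{\norm{X^m\e^{-\ii tH}\psi}^2}{t^{2m}}=\int v(\lambda)^{2m}\dd\mu_\psi(\lambda).
\end{equation}
\item[(c)] For every $m>0$ and $\psi\in\ell^2(V)$,
\[
\liminf_{t\to+\infty}\frac{\norm{X^m\e^{-\ii tH}\psi}^2}{t^{2m}}\ge\int_Iv(\lambda)^{2m}\dd\mu_\psi(\lambda).
\]
Thus $\norm{X^m\e^{-\ii tH}\psi}\asymp t^m$ as $t\to+\infty$ whenever $\norm{X^m\psi}<\infty$ and $\one_I(H)\psi\ne0$. The last condition holds for every nonzero $\psi\ge0$, in particular for $\delta_o$.
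\end{enumerate}
\end{theorem}

\begin{example}[hyperbolic tilings]
The tiling by regular $p$-gons meeting $q$ at each vertex, with $(p-2)(q-2)>4$, is invariant under a torsion-free cocompact Fuchsian group. The theorem applies to its vertex graph, with any potential that is periodic under such a group.
\end{example}

\begin{example}[surface groups]
Take any Cayley graph of a right-orderable non-elementary hyperbolic group, for instance an orientable surface group of genus at least two, and $H=\mathcal A$. Then \emph{every} nonzero finitely supported $\psi$ is ballistic of all orders. Indeed, $\one_I(H)\psi=\psi*(\one_I(H)\delta_e)$. By Linnell's theorem \cite{Li}, on a right-orderable group the convolution of a nonzero finitely supported function with a nonzero $\ell^2$ function is nonzero.
\end{example}

\begin{remark}
Let $H$ be the transition operator of a lazy, symmetric, irreducible random walk of finite range on $\Gamma$. Laziness gives $\min\sigma(H)>-E$. Part (a) and Watson's lemma then yield a complete asymptotic expansion $H^n(x,y)\sim E^n\sum_{k\ge0}c_k(x,y)n^{-3/2-k}$. Its first term is the local limit theorem of \cite{Go}.
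\end{remark}

After adding a constant and rescaling, we assume from now on that $H$ has nonnegative entries, $\sigma(H)\subset[0,1]$ and $E=1$.

\section{The Green function at the top of the spectrum}\label{sec:green}

\subsection{Background}
We write $\nabla_x$ and $\nabla_y$ for differences across arbitrary edges $x\sim x'$ and $y\sim y'$. The next proposition is proved in the appendix.

\begin{proposition}\label{prop:edge}
The kernel $G(x,y)=\sum_{n\ge0}H^n(x,y)$ is finite, and $G(x',y)\asymp G(x,y)$ for $x'\sim x$. Moreover, for some $\alpha>0$,
\begin{gather}
\sum_{y:\,d(x,y)=n}G(x,y)^2\le C,\qquad \e^{-Cd(x,y)}\le G(x,y)\le C\e^{-cd(x,y)},\label{eq:sphere}\\
G(x,y)\asymp G(x,z)G(z,y)\quad\text{when $(x|y)_z$ is bounded},\label{eq:ancona}\\
|\nabla_x\nabla_y\log G(x,y)|\le C\e^{-\alpha d(x,y)}.\label{eq:strong}
\end{gather}
\end{proposition}

We record two consequences, in the notation of \eqref{eq:jh}. By \eqref{eq:ancona} and exponential decay,
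\begin{equation}\label{eq:W}
W(x,z,y):=\frac{G(x,z)G(z,y)}{G(x,y)}\asymp G(\sigma_{\lfloor j\rfloor},z)^2\asymp\sum_{i=0}^nG(\sigma_i,z)^2 .
\end{equation}
If $d(z,z')$ is bounded, summing \eqref{eq:strong} along $[x,y]$ and $[z,z']$ gives
\begin{equation}\label{eq:Y}
|\log Y|\le C\e^{-\alpha(x|y)_z},\qquad Y=Y(x,y;z,z'):=\frac{G(x,z')G(y,z)}{G(x,z)G(y,z')} .
\end{equation}

Set $\epsilon=\alpha/2$. Let $\sB$ be the Banach space of $\Gamma$-invariant functions on $V\times V$ with finite norm
\[
\norm f_{\sB}=\sup_{d(x,y)\le1}|f(x,y)|+\sup\e^{\epsilon d(x,y)}|\nabla_x\nabla_yf(x,y)| .
\]
It contains $\log G$. Summation along geodesics shows that
\begin{equation}\label{eq:add}
|\nabla_xf|+|\nabla_yf|\le C\norm f_{\sB},\qquad |f(x,y)-f(x,z)-f(z,y)|\le C\norm f_{\sB}\quad\text{for } z\in[x,y].
\end{equation}

\begin{theorem}\label{thm:cont}
There is a bounded holomorphic map $\kappa\mapsto\Phi_\kappa\in\sB$ on a disc $|\kappa|<\kappa_0$, real for real $\kappa$, such that
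\[
G_{1+\kappa^2}(x,y)=\e^{\Phi_\kappa(x,y)}\qquad\text{whenever }\Re\kappa>0 .
\]
Moreover, $\partial_\kappa\Phi_\kappa(x,x)<0$ at $\kappa=0$.
\end{theorem}

\subsection{A transfer operator}
We first define a Markov chain that moves towards a target $y$ and depends regularly on it. Let $K$ be as in Lemma~\ref{lem:glue}. By \eqref{eq:W} and \eqref{eq:sphere}, there are $w_0>0$ and $K'\ge K$ such that $W\ge2w_0$ when $(x|y)_z\le K$, and $W\le w_0$ when $(x|y)_z>K'$. Fix an integer $R>2K'+3\delta$. For $d(x,y)\ge R$, let $q(x,\cdot\,;y)$ be the probability distribution proportional to
\[
z\longmapsto\one_{\{R\le d(x,z)\le2R\}}\,\bigl(W(x,z,y)-w_0\bigr)_+ .
\]
The normalizing sum is bounded above and below. If $0<d(x,y)<R$ the chain jumps to $y$, and at $y$ it is killed. Every step decreases the distance to $y$. By \eqref{eq:strong},
\begin{equation}\label{eq:q}
|\nabla_yq(x,z;y)|\le C\e^{-\alpha d(x,y)} .
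\end{equation}

Each trajectory $x=x_0,x_1,\dots$ satisfies
\begin{equation}\label{eq:track}
(x|y)_{x_i}\le K'+\delta .
\end{equation}
Indeed, assume this for $i$, and let $x_{i+1}\neq y$. Since $(x_{i+1}|y)_{x_i}\ge R-K'$, \eqref{eq:hyp} gives $(x|x_{i+1})_{x_i}\le K'+2\delta$. Hence $(x|x_i)_{x_{i+1}}>K'+\delta$. As $(x_i|y)_{x_{i+1}}\le K'$, \eqref{eq:hyp} gives the claim for $i+1$.

Let $\sC$ be the Banach space of $\Gamma$-invariant functions on $V\times V$ that vanish on the diagonal and have finite norm
\[
\norm g_{\sC}=\sup\e^{\epsilon d(x,y)}|\nabla_yg(x,y)| .
\]
We have $\norm g_\infty\le C\norm g_{\sC}$, so multiplication is continuous on $\sC$. Its unit is $\one:=\one_{\{x\ne y\}}$. Define
\[
\cL g(z,y)=\sum_xq(x,z;y)\frac{G(x,y)^2}{G(z,y)^2}\,g(x,y),\qquad z\ne y .
\]
This operator preserves positivity, and $\cL^ng$ only involves values of $g$ on $\{d>n\}$. The chain visits $z$ at most once, so \eqref{eq:track}, \eqref{eq:ancona} and \eqref{eq:sphere} give
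\begin{equation}\label{eq:cesaro}
\sum_{i=0}^n\cL^i\one(z,y)\le C\sum_{x:\,d(x,z)\le2Rn}G(x,z)^2\le C(n+1).
\end{equation}

\begin{lemma}\label{lem:L}
The operator $\cL$ is bounded on $\sC$ and has the following properties.
\begin{enumerate}
\item[(i)] If $0\le g\in\sC$ does not tend to $0$ as $d(x,y)\to\infty$, then $\inf_{d\ge R}\cL^ng>0$ for some $n$.
\item[(ii)] Either $1-\cL$ is invertible, or $1$ is an isolated, algebraically simple eigenvalue. In the second case the spectral projection is $g\mapsto\omega(g)\Theta_0$, where $\omega$ is a positive functional, $\omega(\one)=1$, $\Theta_0\ge0$ and $\inf_{d\ge R}\Theta_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For some $c_0>0$ there are pairs $(a,b)$ with $g(a,b)\ge2c_0$ and $L=d(a,b)$ arbitrarily large. Given $(z,y)$ with $d(z,y)\ge R$, Lemma~\ref{lem:glue} provides $x=\gamma a$ with $d(\gamma b,z)\le K$ and $d(x,y)\ge L+d(z,y)$. The $i$-th vertex of $[z,y]$ is at distance at least $L+i$ from $x$. Therefore $|g(x,y)-g(a,b)|\le C\norm g_{\sC}\e^{-\epsilon L}\le c_0$, once $L$ is fixed large enough.

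Cut $[x,z]$ into $n$ steps of lengths in $[R,2R]$, with $n$ depending only on $L$. The division points satisfy $d(x_i,y)\ge R$ and $(x_i|y)_{x_{i+1}}\le(x|y)_z\le K$. Each step thus has probability at least $c$, and $\cL^ng(z,y)$ is bounded below.

(ii) In $\nabla_y\cL^ng$ the difference falls either on $g$ or on the coefficients. In the first case the distance to $y$ has increased by at least $n$, and we use \eqref{eq:cesaro}. In the second we use \eqref{eq:strong} and \eqref{eq:q}. This gives
\[
\norm{\cL^ng}_{\sC}\le C(n+1)\e^{-\epsilon n}\norm g_{\sC}+C_n\norm g_\infty ,
\]
and in particular $\cL$ is bounded. The unit ball of $\sC$ is totally bounded for $\norm\cdot_\infty$, since its elements are determined up to $C\e^{-\epsilon N}$ by their values on $\{d\le N\}$. By Hennion's theorem \cite{He}, these two facts imply that the essential spectral radius is at most $\e^{-\epsilon}$.

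By \eqref{eq:cesaro} there is no eigenvalue of modulus greater than $1$, and the positive operators $(1-r)\sum_nr^n\cL^n$ stay bounded for $\norm\cdot_\infty$ as $r\uparrow1$. So if $1\in\sigma(\cL)$, it is a simple pole of the resolvent, with a positive spectral projection $\Pi$. In particular $\Theta_0:=\Pi\one\ne0$.

Let $\Theta\ge0$ be a nonzero fixed vector. Then $\Theta=\frac1n\sum_{i=n}^{2n-1}\cL^i\Theta\le C\sup_{d>n}\Theta$ for all $n$. Hence (i) applies, and $\inf_{d\ge R}\Theta>0$. Now let $g$ be any real fixed vector and $s=\inf_{d\ge R}g/\Theta_0$. The fixed vector $g-s\Theta_0=\cL^R(g-s\Theta_0)$ is nonnegative, and its infimum on $\{d\ge R\}$ is zero. It must vanish, so $\Pi$ has rank one.
\end{proof}

\subsection{Analytic continuation}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
We look for solutions of $Hu=\lambda u$ off $y$ in the form $u(x)=G(x,y)\e^{f(x,y)}$. Steps 1 and 2 turn this into an equation in $\sC$. Step 3 studies its neutral direction, and Step 4 solves it.

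\smallskip\noindent\emph{Step 1.} For $\Theta\in\sC$ define
\begin{equation}\label{eq:K}
\cK\Theta(x,y)=\sum_{z,z'}\Theta(z,y)q(z,z';y)\frac{G(z,y)^2}{G(x,y)}\Bigl(\frac{G(x,z)}{G(y,z)}-\frac{G(x,z')}{G(y,z')}\Bigr).
\end{equation}
We claim that the sum converges absolutely and that $\cK\colon\sC\to\sB$ is bounded.

The summand equals $\Theta q\cdot W\cdot(1-Y)$. Fix edges $x\sim x'$, $y\sim y'$ and points $z,z'$ with $d(z,z')\le2R$. Let $n,j,h$ be as in \eqref{eq:jh}, so that $d(x,z)=j+h$ and $d(y,z)=n-j+h$. For a function $F$ on $\{x,x'\}\times\{y,y'\}$, put
\[
[F]=\max_{a,b\in\{0,1\}}\e^{a\alpha j+b\epsilon(n-j)}\,|\nabla_x^a\nabla_y^bF(x,y)| .
\]
The Leibniz rule gives $[FF']\le C[F][F']$. We estimate the three factors.
\begin{itemize}
\item By \eqref{eq:q}, $[\Theta q]\le C\norm\Theta_{\sC}$.
\item By \eqref{eq:Y} and \eqref{eq:strong}, the differences $\nabla_x$, $\nabla_y$, $\nabla_x\nabla_y$ of $\log W$ are $O(\e^{-\alpha j})$, $O(\e^{-\alpha(n-j)})$, $O(\e^{-\alpha n})$. Hence $[W]\le CW(x,z,y)$.
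\item We have $\log Y=O(\e^{-\alpha h})$, and its three differences are $O(\e^{-\alpha(j+h)})$, $O(\e^{-\alpha(n-j+h)})$ and $0$. Hence $[1-Y]\le C\e^{-\alpha h}$.
\end{itemize}
The numbers $j\in[0,n]$ and $h\ge0$ lie in $\frac12\mathbb Z$. By \eqref{eq:W} and \eqref{eq:sphere}, the sum of $W(x,z,y)$ over all $z$ with given $j,h$ is at most $C$. Therefore $|\cK\Theta(x,y)|\le C(n+1)\norm\Theta_{\sC}$, and
\[
|\nabla_x\nabla_y\cK\Theta(x,y)|\le C\norm\Theta_{\sC}\sum_{j,h}\e^{-\alpha h-\alpha j-\epsilon(n-j)}\le C\norm\Theta_{\sC}\,\e^{-\epsilon n},
\]
because $\alpha>\epsilon$. This proves the claim.

\smallskip\noindent\emph{Step 2.} Let $f=\cK\Theta$. Multiply \eqref{eq:K} by $G(x,y)$ and apply $1-H$ in the variable $x$. Since $(1-H)G(\cdot,z)=\delta_z$, we find
\begin{equation}\label{eq:lin}
(1-H)(Gf)=G\,(\Theta-\cL\Theta)\qquad\text{for }x\ne y,
\end{equation}
where products of kernels are pointwise. For $x\neq y$, put $p(x')=H(x,x')G(x',y)/G(x,y)$, so that $\sum_{x'}p(x')=1$. With $D(x')=f(x',y)-f(x,y)$, define
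\[
\cN(\Theta)(x,y)=\sum_{x'\sim x}p(x')\bigl(\e^{D(x')}-1-D(x')\bigr).
\]
As functions of $y$, both $p(x')$ and $D(x')$ are bounded, with differences $O(\e^{-\epsilon d(x,y)})$. By Step 1, the bounds on $D$ are linear in $\norm\Theta_{\sC}$. Thus $\cN\colon\sC\to\sC$ is holomorphic and vanishes to second order at $0$.

For $u=G\e^f$ we have $Hu/u=\sum p\,\e^D$ off $y$. By \eqref{eq:lin}, $\sum pD=-(1-\cL)\Theta$. So $Hu=\lambda u$ holds off $y$ exactly when
\begin{equation}\label{eq:ric}
(1-\cL)\Theta+(\lambda-1)\one=\cN(\Theta).
\end{equation}
In that case $(\lambda-H)u=c_y\delta_y$, where $c_y$ is $\Gamma$-invariant, holomorphic in $(\Theta,\lambda)$, and equal to $1$ at $(0,1)$.

Suppose that $1-\cL$ were invertible. The implicit function theorem would give a small real solution for some $\lambda<1$. Then $u>0$ and $Hu\le\lambda u$, and Schur's test would give $\norm H\le\lambda$, which is false. Hence the second case of Lemma~\ref{lem:L}(ii) holds.

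\smallskip\noindent\emph{Step 3.} Let $f_0=\cK\Theta_0$. We show that
\begin{equation}\label{eq:lower}
\sum_{z:\,d(z,y)\le N}G(z,y)^2\ge cN,\qquad f_0(x,y)\ge c\,d(x,y)-C .
\end{equation}
Fix $y$ and regard $\phi(z,z')=\Theta_0(z,y)q(z,z';y)G(z,y)^2$ as a flow directed towards $y$. Since $\cL\Theta_0=\Theta_0$, it is conserved at every other vertex. Let $m_y$ be the total flow into $y$, and let $B_N$ be the ball of radius $N\ge R$ about $y$. For any function $a$ on $V$,
\begin{equation}\label{eq:flux}
\sum_{z\in B_N}\sum_{z'}\phi(z,z')\bigl(a(z)-a(z')\bigr)+m_ya(y)=\sum_{z\notin B_N,\ z'\in B_N}\phi(z,z')a(z').
\end{equation}
Taking $a=1$ gives $0<m_y\le C\sum_{z\in B_{N+2R}\setminus B_N}G(z,y)^2$, and the first inequality follows.

Next take $a(z)=G(x,z)/(G(y,z)G(x,y))$. The left side of \eqref{eq:flux} tends to $f_0(x,y)+m_y/G(y,y)$. The right side is at least $c\sum_{d(z,y)=N+1}W(x,z,y)$. Averaging over $N$ and using \eqref{eq:W}, we get
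\[
f_0(x,y)+C\ge c\sum_{i=0}^{d(x,y)}\liminf_{N\to\infty}\frac1N\sum_{z\in B_N}G(\sigma_i,z)^2\ge c\,d(x,y).
\]

\smallskip\noindent\emph{Step 4.} Write $\Theta=-s\Theta_0+\Psi$ with $\omega(\Psi)=0$. The map $(\Psi,\beta)\mapsto(1-\cL)\Psi+\beta\one$ is an isomorphism from $\ker\omega\times\mathbb C$ onto $\sC$. By the implicit function theorem, \eqref{eq:ric} has a holomorphic solution $(\Psi(s),\lambda(s))$ near $s=0$, real for real $s$. It satisfies
\[
\Psi(s)=O(s^2),\qquad\lambda(s)=1+\tfrac12\omega(\Xi)s^2+O(s^3),
\]
where $\Xi(x,y)=\sum_{x'}p(x')(f_0(x',y)-f_0(x,y))^2$ for $x\ne y$. If $\Xi$ tended to $0$ as $d\to\infty$, we would have $f_0=o(d)$, contrary to \eqref{eq:lower}. So Lemma~\ref{lem:L}(i) gives
\[
\omega(\Xi)=\omega(\cL^{R+n}\Xi)\ge c\,\omega(\cL^R\one)=c>0 .
\]

Let $f^{(s)}=\cK(-s\Theta_0+\Psi(s))$. For small $s>0$ we have $\lambda(s)>1$, and $f^{(s)}\le C-cs\,d$ by \eqref{eq:lower}. Then $u\in\ell^2(V)$ by \eqref{eq:sphere}, and consequently
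\[
G_{\lambda(s)}(x,y)=G(x,y)\,\e^{f^{(s)}(x,y)}/c_y(s).
\]
Since $\omega(\Xi)>0$, the relation $\lambda(s)=1+\kappa^2$ defines a holomorphic coordinate $\kappa$ near $0$, with $\kappa>0$ for $s>0$. Set $\Phi_\kappa=\log G+f^{(s)}-\log c_y(s)$. The asserted identity holds for small $\kappa>0$, hence on a half-disc by analyticity. Finally, \eqref{eq:lower} gives, for small $\kappa>0$,
\[
-\partial_\kappa G_{1+\kappa^2}(x,x)=2\kappa\sum_zG_{1+\kappa^2}(z,x)^2\ge c\kappa\sum_{d(z,x)\le1/\kappa}G(z,x)^2\ge c .\qedhere
\]
\end{proof}

\section{Limiting distributions and moments}\label{sec:dyn}

Call an open interval $J$ \emph{regular} if two conditions hold. First, each of its points has a complex neighborhood with a holomorphic map $z\mapsto\Lambda_z\in\sB$ such that $G_z(x,y)=\e^{\Lambda_z(x,y)}$ for $\Im z>0$. Second,
\[
\rho(\lambda):=-\frac1\pi\sum_{y\in V_f}\Im g_\lambda(y,y)>0\qquad\text{on }J .
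\]
The spectrum is purely AC in such an interval. We put $\tau_\lambda=-\ii\Lambda'_\lambda\in\sB$, so that $\partial_\lambda g_\lambda=\ii\tau_\lambda g_\lambda$.

\subsection{The speed}
For real $f\in\sB$, let $Z_n(f)=\sum_{\cP_n}\e^f$. Gluing and cutting, together with \eqref{eq:add}, give $Z_{m+n}\asymp Z_mZ_n$. By Fekete's lemma there is a number $\pres(f)$ such that
\begin{equation}\label{eq:press}
Z_n(f)\asymp\e^{n\pres(f)},
\end{equation}
uniformly in $n$ and on bounded subsets of $\sB$. The function $\pres$ is convex and Lipschitz. The next lemma is close to the differentiability of Manhattan curves proved by Cantrell and Tanaka \cite{CT}. We give a direct argument.

\begin{lemma}\label{lem:lln}
Let $f,T\in\sB$ be real, with $\pres(f)=0$. Then $s\mapsto\pres(f+sT)$ has a derivative $\theta$ at $0$, and $\sum_{\cP_n}\e^f|T/n-\theta|^2\to0$.
\end{lemma}

\begin{proof}
Let $\theta_-\le\theta_+$ be the one-sided derivatives. The measures $\nu_n=\sum_{\cP_n}\e^f\delta_{T/n}$ have uniformly bounded masses and supports. By \eqref{eq:press} and the exponential Markov inequality, their mass outside any neighborhood of $[\theta_-,\theta_+]$ tends to $0$. It remains to exclude $\theta_-<\theta_+$.

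For fixed $u>0$ and large $n$, convexity and \eqref{eq:press} give
\[
\int\e^{u(\xi-\theta_+)}\dd\nu_n(\xi)=\e^{-u\theta_+}Z_n(f+uT/n)\ge c .
\]
The region $\xi>\theta_++1/u$ contributes $o(1)$, and the region $\xi<\theta_+-\eta$ contributes at most $C\e^{-u\eta}$. Taking $u$ large, we see that every neighborhood $U$ of $\theta_+$ has $\liminf\nu_n(U)\ge c$, with $c$ independent of $U$. The same holds at $\theta_-$.

Now glue $\cP_{in}\times\cP_{(N-i)n}$ into $\cP_{Nn}$, for $0<i<N$. Every neighborhood $U$ of $\frac iN\theta_++\frac{N-i}N\theta_-$ then has $\liminf_n\nu_{Nn}(U)\ge c$, with $c$ independent of $N$. If $\theta_-<\theta_+$, these $N-1$ points are distinct. For large $N$ this contradicts the bound on the total mass.
\end{proof}

\begin{lemma}\label{lem:speed}
On a regular interval the limit \eqref{eq:v} exists, and
\[
v(\lambda)\asymp\rho(\lambda),\qquad\sum_{\cP_n}|g_\lambda|^2\asymp1,\qquad\sum_{\cP_n}|g_\lambda|^2\Bigl|\frac{\tau_\lambda}n-\frac1{v(\lambda)}\Bigr|^2\longrightarrow0 .
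\]
The implied constants depend on $\lambda$ only through a bound on $\norm{\Lambda_\lambda}_{\sB}$.
\end{lemma}

\begin{proof}
The resolvent identity gives $\eta\sum_nZ_n(2\Re\Lambda_{\lambda+\ii\eta})\to\pi\rho(\lambda)$ as $\eta\downarrow0$. By \eqref{eq:press}, for small $\eta$,
\begin{equation}\label{eq:eta}
-\pres(2\Re\Lambda_{\lambda+\ii\eta})\asymp\eta/\rho(\lambda).
\end{equation}
In particular $\pres(2\Re\Lambda_\lambda)=0$ throughout the interval, which is the second assertion. In $\sB$ we have
\[
\Re\Lambda_{\lambda+s+\ii\eta}=\Re\Lambda_\lambda-s\Im\tau_\lambda-\eta\Re\tau_\lambda+O(s^2+\eta^2).
\]
Apply Lemma~\ref{lem:lln} with $f=2\Re\Lambda_\lambda$. For $T=\Im\tau_\lambda$ the derivative is zero, since $\pres(2\Re\Lambda_{\lambda+s})=0$. For $T=\Re\tau_\lambda$ it is a number $\theta\asymp1/\rho(\lambda)$, by \eqref{eq:eta}. As $\Im(\overline{g_\lambda}\partial_\lambda g_\lambda)=|g_\lambda|^2\Re\tau_\lambda$, the limit \eqref{eq:v} equals $1/\theta$.
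\end{proof}

\subsection{The evolution}
Write $U_t=\e^{-\ii tH}$.

\begin{theorem}\label{thm:dist}
Let $J$ be regular and $\psi=\one_J(H)\psi$. For every continuous function $F$ on $[0,\infty]$,
\begin{equation}\label{eq:dist}
U_t^*F(X/t)U_t\psi\longrightarrow F(v(H))\psi\qquad\text{as }t\to+\infty .
\end{equation}
\end{theorem}

In particular, for normalized $\psi$, the law of $|x|/t$ under $|U_t\psi(x)|^2$ converges to the image of $\mu_\psi$ under $v$.

\begin{proof}
Let $S(t)=U_t^*(1+X/t)^{-1}U_t$. By the Stone--Weierstrass theorem it suffices to show that $S(t)\to(1+v(H))^{-1}$ strongly on the range of $\one_J(H)$. By density, it is enough to prove
\[
r(t):=\norm{S(t)(1+v(H))\varphi-\varphi}\longrightarrow0
\]
for $\varphi=(\chi/v)(H)\delta_y$, where $y\in V$ and $\chi\in C_c^\infty(J)$. Since $\norm{S'(t)}\le C/t$, this follows if $T^{-1}\int_T^{2T}r(t)^2\dd t\to0$.

With $g_\lambda=g_\lambda(x,y)$, Stone's formula gives
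\begin{equation}\label{eq:stone}
r(t)^2=\frac1{4\pi^2}\sum_x\frac1{(t+|x|)^2}\Bigl|\int\e^{-\ii t\lambda}\Bigl(t-\frac{|x|}{v(\lambda)}\Bigr)\chi(\lambda)\,(\overline{g_\lambda}-g_\lambda)\dd\lambda\Bigr|^2 .
\end{equation}
This is the squared norm of $(1+X/t)^{-1}U_t(1+v(H))\varphi-U_t\varphi$. By Lemma~\ref{lem:upper} with $m=0$, the terms with $|x|>MT$ contribute $O(M^{-2})+o(1)$ for $t\in[T,2T]$. We may therefore fix $M$, restrict to $|x|\le MT$, and treat $g_\lambda$ and $\overline{g_\lambda}$ separately.

For $g_\lambda$, integration by parts replaces $t\chi$ by $\tau_\lambda\chi-\ii\chi'$. By Plancherel's theorem in $t$, the time average of this part is at most
\[
\frac C{T^3}\int_{\operatorname{supp}\chi}\ \sum_{|x|\le MT}\Bigl(1+\Bigl|\tau_\lambda(x,y)-\frac{|x|}{v(\lambda)}\Bigr|^2\Bigr)|g_\lambda(x,y)|^2\dd\lambda .
\]
This tends to $0$ by Lemma~\ref{lem:speed} and dominated convergence.

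For $\overline{g_\lambda}$, put $b_t(x)=\int\e^{-\ii t\lambda}\xi(\lambda)\overline{g_\lambda(x,y)}\dd\lambda$. We must show that
\[
\frac1T\int_T^{2T}\sum_{|x|\le MT}|b_t(x)|^2\dd t\longrightarrow0
\]
for $\xi=\chi$ and $\xi=\chi/v$. By Plancherel and Lemma~\ref{lem:speed}, this average is at most $CM\norm\xi_{L^2}^2$ for $\xi$ supported in a fixed compact subset of $J$. So we may assume that $\xi$ is smooth. Let $\hat\xi(t)=\int\e^{-\ii t\lambda}\xi(\lambda)\dd\lambda$. From $G_{\lambda-\ii\eta}=\ii\int_{-\infty}^0\e^{\ii s(\lambda-\ii\eta)}U_s\dd s$ we get
\[
b_t=\ii\int_{-\infty}^0\hat\xi(t-s)U_s\delta_y\dd s .
\]
Hence $\norm{b_t}\le\int_t^\infty|\hat\xi|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\lambda=1-k^2$ with $k>0$ small, Theorem~\ref{thm:cont} gives $g_\lambda=\e^{\Phi_{\ii k}}$. Each $G_z(x,x)$ is bounded for nonreal $z$ near $1$, so the spectrum is purely AC near $1$. The spectral density is $(\e^{\Phi_{-\ii k}}-\e^{\Phi_{\ii k}})/(2\pi\ii)$. It is an odd analytic function of $k$, and on the diagonal its derivative at $0$ is positive. This proves (a) for $E_0$ close to $1$. It also shows that $I$ is regular, with $\rho(\lambda)\asymp k$ and $\norm{\Lambda_\lambda}_{\sB}$ bounded. Lemma~\ref{lem:speed} gives $v(\lambda)\asymp k$.

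Apply Theorem~\ref{thm:dist} to $F(s)=\min(s,M)^m$. Letting $M\to\infty$ with the help of Lemma~\ref{lem:upper} gives \eqref{eq:limit}.

For arbitrary $\psi$, taking adjoints in \eqref{eq:dist} shows that $\one_I(H)U_t^*F(X/t)U_t\psi$ converges weakly to $F(v(H))\one_I(H)\psi$. Weak lower semicontinuity of the norm gives the inequality in (c), and the matching upper bound is Lemma~\ref{lem:upper}. Finally, let $\psi\ge0$ with $\psi(x)>0$. Then $\langle\psi,H^n\psi\rangle\ge\psi(x)^2H^n(x,x)$, and $H^n(x,x)^{1/n}\to1$ by (a). So $1\in\operatorname{supp}\mu_\psi$. Since $1$ is not an eigenvalue, $\mu_\psi(I)>0$.
\end{proof}

\section{Epilogue: universal covers}\label{sec:trees}

On trees the regular intervals carry the whole continuous spectrum. This answers the question in \cite[Remark~4.2]{BS}.

\begin{corollary}
Let $H$ be periodic on the universal cover of a finite connected graph of minimal degree at least two, other than a cycle. Define $v$ by \eqref{eq:v} on regular intervals, and $v=0$ elsewhere. Then \eqref{eq:limit} holds for all $m>0$ and all $\psi$ with $\norm{X^m\psi}<\infty$. The limit is positive if and only if $\psi$ has a nonzero AC component.
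\end{corollary}

\begin{proof}
Along a geodesic, $G_z(x_0,x_n)=G_z(x_0,x_0)\prod_i\zeta_z(x_i,x_{i+1})$, where $\zeta_z(x,y)=G_z(x,y)/G_z(x,x)$; see \cite[Section~4.1]{BS}. Finitely many functions of $z$ occur as factors. They do not vanish for $\Im z>0$, and they are algebraic by \cite{ABS}. Off a finite subset of $\mathbb R$ they therefore continue analytically without zeros.

Summing their logarithms defines $\Lambda_z\in\sB$, because the mixed differences vanish for $d\ge3$. The function $\rho$ is analytic off the same finite set. So the spectrum is a union of regular intervals and a countable set. The latter carries only eigenvectors, for which \eqref{eq:dist} is immediate with $v=0$. Hence \eqref{eq:dist} holds for all $\psi$, and Lemma~\ref{lem:upper} gives the moments as before. The last assertion holds because $v>0$ on regular intervals.
\end{proof}

\appendix
\section{Upper bounds and Ancona inequalities}\label{sec:app}

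\subsection{Moments}
The following is a variant of \cite[Theorem~A.1]{BS}.

\begin{lemma}\label{lem:upper}
If $m\ge0$ and $\norm{X^m\psi}<\infty$, then $\norm{X^mU_t\psi}=O(t^m)$ as $t\to+\infty$, and for $M>0$,
\[
\limsup_{t\to+\infty}\norm{(X/t)^m\one_{\{X>Mt\}}U_t\psi}\le C_m\norm\psi/M .
\]
\end{lemma}

\begin{proof}
For $t\ge1$ and $w=(1+\min(X,N)/t)^m$, we have $\norm{wHw^{-1}-H}\le C_m/t$. The Dyson series gives $\norm{wU_tw^{-1}}\le C_m$. Letting $N\to\infty$, we obtain
\[
\norm{(1+X/t)^mU_t\psi}\le C_m\norm{(1+X/t)^m\psi},
\]
and the right side tends to $C_m\norm\psi$. For the second claim, apply this with exponent $m+1$ to a finitely supported approximation of $\psi$, and with exponent $m$ to the remainder.
\end{proof}

The rest of the appendix proves Proposition~\ref{prop:edge}. The sphere bound and the random barriers follow \cite{Go}, and the passage to Ancona's inequalities follows \cite{GL}.

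\subsection{Sums over spheres}
The weight of a path is the product of the entries of $H$ along it, and $G(x,y)$ is the total weight of the paths from $x$ to $y$. There is a similar expansion for $G_\lambda=\sum_n\lambda^{-n-1}H^n$. Uniformly in $1<\lambda\le2$, it gives
\[
G_\lambda(x',y)\asymp G_\lambda(x,y)\quad(x'\sim x),\qquad G_\lambda(x,y)\ge\frac{G_\lambda(x,z)G_\lambda(z,y)}{G_\lambda(z,z)} .
\]
In particular $G_\lambda(z,z)\asymp G_\lambda(o,o)$. Let $u_n=G_\lambda(o,o)^{-2}\sum_{\cP_n}G_\lambda^2$. Gluing gives $u_mu_n\le Cu_{m+n}$. Since $u_n\to0$, it follows that $u_n\le C$, uniformly in $\lambda$.

For $x\ne y$, the difference $G_\lambda(x,x)-G_\lambda(x,y)^2/G_\lambda(y,y)$ counts the loops at $x$ that avoid $y$. Appending a geodesic turns them into first-passage paths to $y$, whose total weight $G_\lambda(x,y)/G_\lambda(y,y)$ is bounded in $\lambda$. So this difference is bounded in $\lambda$. If $G(o,o)$ were infinite, we would thus have $\liminf_{\lambda\downarrow1}u_n\ge c|\cP_n|$, contradicting exponential growth. Hence $G$ is finite, and the first bound in \eqref{eq:sphere} holds.

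\subsection{Paths avoiding a ball}

\begin{lemma}\label{lem:avoid}
There is $c>0$ such that, for all large $n$ and all $y\in[x,z]$, the paths from $x$ to $z$ avoiding $B(y,n)$ have total weight at most $2^{-\e^{cn}}$.
\end{lemma}

\begin{proof}
In this proof $|u|=d(u,y)$, and we may assume $|x|,|z|>n$. For small $a=a(\delta)>0$, the construction of visual metrics \cite[Section~5]{Va} gives a symmetric function $\varrho$ on $V\times V$ that satisfies the triangle inequality and
\[
\tfrac14\e^{-a(u|v)_y}\le\varrho(u,v)\le\e^{-a(u|v)_y}.
\]
Then $\phi=\varrho(x,\cdot)$ satisfies $\phi(x)\le\e^{-an}$, $\phi(z)\ge\frac14$ and $|\phi(u)-\phi(v)|\le\e^{-a(u|v)_y}$.

Let $N=\lceil\e^{cn}\rceil$ with $c<a$. For $1\le i\le N$, choose $\theta_i$ independently and uniformly in $[\frac{2i}{16N},\frac{2i+1}{16N}]$. Set $A_0=\{x\}$, $A_{N+1}=\{z\}$ and
\[
A_i=\{u:\ |u|>n,\ |\phi(u)-\theta_i|\le\e^{-a(|u|-1)}\}.
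\]
On a path avoiding the ball, the first vertex with $\phi\ge\theta_i$ belongs to $A_i$. By Cauchy--Schwarz the total weight is at most $\prod_{i=0}^NS_i^{1/2}$, where $S_i=\sum_{A_i\times A_{i+1}}G^2$.

For large $n$, a pair $(u,v)\in A_i\times A_{i+1}$ has $|\phi(u)-\phi(v)|\ge1/(32N)$. Hence $(u|v)_y\le r:=a^{-1}\log(32N)$. Also $\mathbb P(u\in A_i)\le CN\e^{-a|u|}$ for $1\le i\le N$. Let $\mathrm D$ be the maximal degree. By \eqref{eq:jh}, an orbit in $\cP_k$ contains at most $C(k+1)\mathrm D^r$ pairs with $(u|v)_y\le r$. Those outside the ball have $|u|+|v|\ge n+k/2$. The sphere bound therefore gives
\[
\mathbb ES_i\le CN^2\mathrm D^r\e^{-an},\qquad0<i<N .
\]
For $i=0$, the relevant points $v$ with given $|v|$ lie on at most $2r+1$ spheres about $x$. So $\mathbb ES_0\le CN(r+1)\e^{-an}$, and likewise for $S_N$. Altogether $\mathbb E\sum_iS_i\le CN^C\e^{-an}\le\frac14$, if $c$ is small and $n$ large. Some choice of the $\theta_i$ thus makes every $S_i\le\frac14$.
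\end{proof}

\subsection{Factorization}
Let $G_\Omega$ count only the paths contained in $\Omega\subset V$.

\begin{lemma}\label{lem:rel}
Suppose that each $u\in\Omega$ is joined to $y$ inside $\Omega$ by a path of length at most $d(u,y)+L$. If $x,z\in\Omega$ and $(x|z)_y\le L$, then $G_\Omega(x,z)\asymp G_\Omega(x,y)G_\Omega(y,z)$, with constants depending only on $L$ and $H$.
\end{lemma}

\begin{proof}
The lower bound comes from the paths through $y$. For the upper bound, parametrize $[x,z]$ as $(\sigma_i)$ with $d(\sigma_0,y)\le C$, and put $B_i=\Omega\cap B(\sigma_i,|i|/10)$. For $i,j\ge0$, let $M(i,j)\ge0$ be the least constant such that
\[
G_\Omega(u,v)\le M(i,j)\,G_\Omega(u,y)G_\Omega(y,v)\qquad(u\in B_{-i},\ v\in B_j).
\]
It is bounded when $i$ and $j$ are bounded.

Suppose $i\ge j$ and $i$ is large, and let $i'=\lceil i/2\rceil$. The hypothesis on $\Omega$ gives $G_\Omega(u,v)\ge\e^{-Ci}$. Since quadrilaterals are thin, $[u,v]$ passes at bounded distance from $\sigma_{-i'}$. By Lemma~\ref{lem:avoid}, the paths in $\Omega$ that miss $B_{-i'}$ have weight at most $2^{-i}G_\Omega(u,v)$.

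Split the other paths at their first vertex $w\in B_{-i'}$, and let $F(w)$ be the weight of the initial parts. They contribute $\sum_wF(w)G_\Omega(w,v)$, while $\sum_wF(w)G_\Omega(w,y)\le G_\Omega(u,y)$. Hence
\[
M(i,j)\le(1-2^{-i})^{-1}M(i',j).
\]
The case $j\ge i$ is symmetric. Iterating, we bound $M$ by $C\prod_{i\ge1}(1-2^{-i})^{-2}$.
\end{proof}

Taking $\Omega=V$ proves \eqref{eq:ancona}. Counting loops at $x$ through $y$ gives
\[
G(x,y)^2\le G(y,y)\sum_{n\ge2d(x,y)}H^n(x,x),
\]
so $G(x,y)\to0$ as $d(x,y)\to\infty$. By \eqref{eq:ancona} the decay is exponential. The lower bound in \eqref{eq:sphere} is the weight of one geodesic.

It remains to prove \eqref{eq:strong}. Let $\sigma_0=x,\dots,\sigma_n=y$ be a geodesic, let $y'\sim y$, and put $\pi(u)=(u|y)_x$, a $1$-Lipschitz function. Fix an integer $L>\delta+2$. For $1\le k\le(n-2)/L$, set $\Omega_k=\{\pi\le kL\}$; it contains neither $y$ nor $y'$.

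Each $u\in\Omega_k$ is joined to $\sigma_{kL}$ inside $\Omega_k$ as follows. Follow $[u,x]$ until the distance to $x$ is $\max(0,\lfloor\pi(u)\rfloor-C)$, cross to $\sigma$, and follow $\sigma$. By \eqref{eq:jh} this path has length at most $d(u,\sigma_{kL})+C$. Next, let $v,w\in\Omega_k$ satisfy $\pi(v)\le(k-1)L+1$ and $\pi(w)\ge kL-1$. Then \eqref{eq:hyp} gives $(v|w)_x\le\pi(v)+\delta$, and so $(v|w)_{\sigma_{kL}}\le C$ by \eqref{eq:jh}. Thus Lemma~\ref{lem:rel} applies to $G_{\Omega_k}(v,w)$.

Let $r(v)=G(v,y')/G(v,y)$, which is bounded above and below. Splitting paths at their first exit from $\Omega_k$ gives, for $v\in\Omega_k$,
\[
r(v)=\sum_{w'\notin\Omega_k}P_k(v,w')r(w'),\qquad P_k(v,w')=\sum_{w\in\Omega_k}G_{\Omega_k}(v,w)H(w,w')\frac{G(w',y)}{G(v,y)} .
\]
Each $P_k(v,\cdot)$ is a probability measure on $\{\pi\le kL+1\}$. By the factorization just established, these measures are uniformly comparable as $v$ ranges over $\{\pi\le(k-1)L+1\}$. The oscillation of $r$ on this set is therefore at most $1-c$ times its oscillation on $\{\pi\le kL+1\}$. Iterating, we get $|r(x')-r(x)|\le C(1-c)^{n/L}$ for $x'\sim x$. This is \eqref{eq:strong}, and Proposition~\ref{prop:edge} is proved.

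\end{document}
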